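\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsfonts,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\smallskip\emph{#1}}
\begin{document}

\title{Log-concavity and sharp tail bounds for polymers in every dimension, with application to the law of the iterated logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $u(t)$ be the partition function of a Brownian polymer in $\R^d$, in a Gaussian environment which is white in time and homogeneous in space, and let $\sigma(t)$ be the standard deviation of $\log u(t)$. Assume that $\sigma$ is not subpolynomial; we prove that this holds at low temperature in every dimension. We determine the tails of $\log u(t)$ down to the scale $\sigma(t)$ itself. An upward deviation of size $N\sigma(t/N)$ has probability $e^{-\Theta(N)}$, and the large deviation rate function gives this probability up to a power of $N$. For non-negative correlations of finite range, a downward deviation of the same size has probability $e^{-\Theta(N^{d+1})}$. If $\sigma(t)\asymp t^\chi$, the tail exponents of every limit law are thus $1/(1-\chi)$ and $(d+1)/(1-\chi)$, as predicted by Zhang and by Monthus and Garel. A key ingredient is a log-concavity property of the weights which the polymer collects in successive time windows. As an application, we prove a two-sided law of the iterated logarithm, with an exact constant on the upper side.
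\end{abstract}

\textbf{AMS MSC codes:} primary 60K37; secondary 60F10, 60F15, 60G15, 82D60

\section{Introduction}

\subsection{Background and context}

Let $W$ be a centered Gaussian field on $\R_+\times\R^d$ with covariance $\min(s,t)Q(x-y)$, and let $b$ be an independent Brownian motion started at $0$. The Brownian polymer has Hamiltonian and partition function
\[
H_t(b)=\int_0^tW(ds,b_s),\qquad u(t)=E_b\big[e^{H_t(b)}\big].
\]
Viens \cite{V} combined Stein's lemma with the Malliavin calculus to study $\log u(t)$ when $Q$ lies between two positive constants. In that case the fluctuation exponent is $\chi=1/2$, and the tails are bounded on both sides by Gaussian tails. He posed the problem of finding the precise deviations of $\log u(t)$, and asked what happens when $Q$ decays. Our article describes these deviations in terms of the standard deviation of $\log u(t)$, in every dimension.

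For short-range correlations the expected answer is not Gaussian. An argument of Zhang \cite{HZ} predicts an upper tail $\exp(-x^{1/(1-\chi)})$ for the normalized free energy. Monthus and Garel \cite{MG1,MG2} tested this numerically, and predicted the exponent $(d+1)/(1-\chi)$ for the lower tail. When $d=1$ and $\chi=1/3$, these are the Tracy--Widom exponents $3/2$ and $3$. They are known for solvable models such as the KPZ equation \cite{CG}, where laws of the iterated logarithm are known as well \cite{Le,BGHK,DG}. Ganguly and Hegde \cite{GH} obtained them for planar last passage percolation, assuming curvature and stretched exponential tails at the scale $t^{1/3}$. In rotationally invariant first passage percolation, concentration at the scale of the standard deviation is the subject of \cite{BSS} in the plane, and \cite{AB} gives exponential tails at a scale $t^{1/2-\eps}$ in all dimensions. We know of no published sharp tail bound at the true scale for a polymer in strong disorder with $d\geq2$.

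Since the true scale is unknown, an estimate which loses even a logarithm of $t$ says nothing about the tails of a limit law, or about iterated logarithms. Such losses can be avoided only if fluctuations at small time scales are geometrically smaller than those at large ones. The key step of our work proves this separation at all scales simultaneously. It rests on the fact that the path, and the environment seen from the path, have a log-concave joint law.

Several other ingredients are borrowed. Coarse-graining of fractional moments follows \cite{CV,La}, and the use of shears to control the path follows \cite{Me}. Bounding a supremum over endpoints by lengthening the polymer, and using positive association to produce a downward deviation, are devices from \cite{BSS,GH}. We use Chen's Gaussian convexity theorem \cite{Ch}, which sharpens the inequality of \cite{PV} and has been applied to two-dimensional polymers in \cite{B+}. Pr\'ekopa's theorem has recently been used for spin glasses in \cite{CHI}.

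\subsection{Summary of results}

Throughout, $Q(0)>0$ and $Q(0)-Q(x)=O(|x|^2)$. Let $\lambda=\lim t^{-1}\E\log u(t)$ and
\[
F_t=\log u(t)-\lambda t,\qquad \sigma(t)=\sqrt{\Var[F_t]}.
\]
The fractional moment exponent and the upper tail rate function are
\[
\psi(m)=\lim_{t\to\infty}\frac1t\log\E\big[e^{mF_t}\big],\qquad I(x)=\sup_{0\leq m\leq1}\big(mx-\psi(m)\big).
\]
We write $f\asymp f'$ when $f/f'$ stays between two positive constants. Our hypothesis is
\begin{equation}
\limsup_{t\to\infty}\frac{\log\sigma(t)}{\log t}>0.\tag{H}
\end{equation}
Some such hypothesis is needed, because in weak disorder $\sigma$ is bounded. We prove (H) in every dimension at low temperature, that is, for $\beta^2Q$ with $\beta$ large. We also prove it at every temperature when $d=1$ and $Q\geq0$, or when $Q$ decays slowly.

\begin{theorem}\label{main}
Assume (H). There are constants $c,C,\delta>0$ such that the following hold for all large $t$.
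\begin{enumerate}
\item For all $N\geq1$, $cN^\delta\leq\sigma(Nt)/\sigma(t)\leq C\sqrt N$. Moreover $-C\sigma(t)\leq\E F_t\leq0$ and $\psi(1/\sigma(t))\asymp1/t$.
\item Let $2\leq N\leq t^\delta$ and $a=N\sigma(t/N)$. Then $tI(a/t)\asymp N$, and
\[
N^{-C}e^{-tI(a/t)}\leq\PP[F_t\geq a]\leq e^{-tI(a/t)}.
\]
\item If $Q$ is non-negative with compact support, then for the same $N$ and $a$,
\[
e^{-CN^{d+1}}\leq\PP[F_t\leq-a]\leq Ce^{-cN^{d+1}}.
\]
\item Let $a(t)=tI^{-1}(t^{-1}\log\log t)$. Almost surely, $\limsup_{t\to\infty}F_t/a(t)=1$. Under the hypothesis of Point 3, with $N(t)=(\log\log t)^{1/(d+1)}$, almost surely
\[
-C\leq\liminf_{t\to\infty}\frac{F_t}{N(t)\,\sigma(t/N(t))}\leq-c.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Point 1 comes from Corollary \ref{scale}. Points 2, 3 and 4 are Theorems \ref{upper}, \ref{lower} and \ref{lil}. The cases in which we verify (H) are in Proposition \ref{hyp}. We neither assume nor prove that the exponent $\chi$ exists; its relation to the tail exponents is Corollary \ref{expo}.
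\end{remark}

Section \ref{PRELIM} sets up the notation and recalls Chen's theorem. Section \ref{TOOLS} presents the log-concavity and coarse-graining tools. Section \ref{MAIN} states and proves the results on the scale and on the tails. Section \ref{APPL} applies them, and lists some open questions. Four lemmas are proved in the Appendix.

\section{Preliminaries: partition functions and Gaussian convexity\label{PRELIM}}

By Brownian scaling, replacing $Q$ by $\rho^2Q(\rho\,\cdot)$ only changes the unit of time. We therefore assume
\begin{equation}\label{norm}
Q(0)\leq1,\qquad Q(0)-Q(x)\leq|x|^2,
\end{equation}
so that $0\leq\lambda\leq1/2$. Until Theorem \ref{growth} is proved, the constants $c,C$ depend only on $d$. Afterwards they may depend on $Q$.

We extend $W$ to negative times, and subtract $\lambda$ per unit time from the Hamiltonian. Let $X(s,x;t,y)$ be the logarithm of the average of $e^H$ over Brownian bridges from $(s,x)$ to $(t,y)$. With $p$ the heat kernel, let
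\[
Z(s,x;t,y)=p_{t-s}(y-x)e^{X(s,x;t,y)},\qquad X_t=X(0,0;t,0),\qquad g(t)=-\E X_t.
\]
A path sampled from the polymer measure is denoted by $\gamma$, and its average for fixed $W$ by $\langle\cdot\rangle$. The symbols $\PP$ and $\E$ include the randomness of $\gamma$. We recall two standard properties.
\begin{enumerate}
\item The environments in disjoint time intervals are independent. Their law is invariant under time reversal, and under every deterministic shear $W(ds,x)\mapsto W(ds,x+f(s))$. In particular the field $X(s,\cdot\,;t,\cdot)$ is stationary on $\R^d\times\R^d$.
\item By Jensen's inequality, $\E F_t$, $\E X_t$, $\log\E e^{mF_t}$ and $\log\E e^{mX_t}$ are superadditive in $t$ for $0<m\leq1$, and
\[
-t/2\leq\E X_t\leq\E F_t\leq0,\qquad\E e^{mX_t}\leq\E e^{mF_t}\leq e^{t\psi(m)}.
\]
The function $\psi$ is convex and non-negative, and $\psi(0)=0$. The Gaussian Poincar\'e inequality gives $\Var[X_t]\leq t$.
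\end{enumerate}

Log-partition functions are convex functions of $W$. The next result is stated in \cite{Ch} in finite dimension. It extends to $W$ by conditioning on finitely many Gaussian coordinates.

\begin{lemma}[Chen]\label{chen}
Let $Y$ be a convex function of $W$ with all exponential moments. Then $\varphi(m)=m^{-1}\log\E e^{mY}$ is convex on $\R$, with $\varphi(0)=\E Y$ and $\varphi'(0)=\Var[Y]/2$. In particular, for $m\geq0$,
\[
\E e^{-m(Y-\E Y)}\leq e^{m^2\Var[Y]/2}\leq\E e^{m(Y-\E Y)}.
\]
\end{lemma}

Instead of $\sigma$, we will work with the non-decreasing scale
\[
G(t)=\log(2+t)+\sup_{0<r\leq t}\Big(g(r)+\sqrt{\Var[X_r]}\Big).
\]
For $t\geq1$ we have $1\leq G(t)\leq Ct$.

\section{Tools: log-concavity and coarse-graining\label{TOOLS}}

\subsection{Log-concavity tools}

Consider the polymer on $[0,T]$, with its endpoint either free or pinned at $0$, and let $F$ be its log-partition function. Let $P_s=\log Z(0,0;s,\gamma_s)$, and let $P'_s$ be the log-partition function from $(s,\gamma_s)$ to the final time, with $P_0=P'_T=0$. Let $\mathcal E$ be an independent standard exponential variable. The \emph{weight} of the window $[s,s']$ is
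\[
w(s,s')=F+\mathcal E-P_s-P'_{s'}.
\]

\begin{lemma}\label{logc}
Let $v_0,\dots,v_K$ be finite linear combinations of weights, with non-negative coefficients, and assume $\E e^{v_0}<\infty$. Then $y\mapsto\E[e^{v_0};\,v_1\geq y_1,\dots,v_K\geq y_K]$ is log-concave on $\R^K$.
\end{lemma}

Taking $K=1$ shows that $F_t+\mathcal E$ and $X_t+\mathcal E$ have log-concave tail functions. Such a tail function drops from at least $3/4$ to at most $1/4$ between the mean minus and plus two standard deviations. Beyond that it therefore decays exponentially on the scale of the standard deviation. Using Lemma \ref{chen} for the other side, we get
\begin{equation}\label{expmom}
\E\exp\big(c|X_r|/G(t)\big)\leq C\qquad(0<r\leq t,\ t\geq1).
\end{equation}

The next lemma says that cutting the polymer at a given time causes only logarithmic errors. The one after it localizes the path.

\begin{lemma}\label{junction}
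For the pinned polymer, with $s,s'\in[1,T-1]$ and $s'\geq s+1$,
\[
\E e^{c|F-P_s-P'_s|}\leq T^C,\qquad\E e^{c(P_{s'}-P_s-X(s,\gamma_s;s',\gamma_{s'}))}\leq T^C.
\]
\end{lemma}

\begin{lemma}\label{tube}
There is $R_0$ such that, for $t\geq1$, the pinned polymer on $[0,t]$ stays within distance $R_0\sqrt{tG(t)}$ of $0$ with probability at least $1/4$. If $X_t^\circ$ is defined like $X_t$, but keeping only the paths which do so, then $\E[(X_t^\circ)^2]\leq CG(t)^2$.
\end{lemma}

\subsection{Coarse-graining tools}

Given $\ell\geq1$, the \emph{cells} are the cubes $\square_z=\ell z+[0,\ell]^d$, $z\in\Z^d$. For an interval $J=[s,t]$, let $M_J(z,z')$ be the supremum of $X(s,x;t,y)$ over $\square_z\times\square_{z'}$. Let
\[
M_r=M_{[0,r]}(0,0),\qquad\Xi_r=\log\int_{\square_0\times\square_0}e^{X(0,x;r,y)}\,dx\,dy.
\]

\begin{lemma}\label{reg}
For $r\geq1$ we have $M_r\leq\Xi_r+R$, where $R\geq0$ and $\E e^R\leq(2r\ell)^C$.
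\end{lemma}

Let $\mu$ be the probability measure on $\square_0\times\square_0$ with density $e^{X(0,x;r,y)-\Xi_r}$. For $A,A',r\geq1$, restricting the path to $\square_0$ at times $0$ and $r$ and using Jensen's inequality gives
\begin{align}
\log Z(-A,0;r+A',0)\geq{}&\Xi_r+\int\big[X(-A,0;0,x)+X(r,y;r+A',0)\big]\,d\mu\nonumber\\
&-\frac{C\ell^2}{\min(A,A',r)}-C\log(A+A'+r).\label{back}
\end{align}
The two terms under the integral are independent of $\mu$.

\begin{lemma}\label{coarse}
Let $q_r(z)=2\exp\big(-\ell^2(|z|_\infty-1)_+^2/2r\big)$.
\begin{enumerate}
\item Cut $[0,t]$ into intervals $J_1,\dots,J_k$ of lengths $r_i\geq1$. Then $e^{F_t}$ and $\sup_xZ(0,0;t,x)$ are at most
\[
\mathcal Z=\sum_{z_1,\dots,z_k}\prod_{i=1}^kq_{r_i}(z_i-z_{i-1})e^{M_{J_i}(z_{i-1},z_i)},\qquad z_0=0.
\]
For $0<m\leq1$ we have $\E\mathcal Z^m\leq\prod_iC\big(1+\frac{r_i}{m\ell^2}\big)^{d/2}\E e^{mM_{r_i}}$. Hence, for $r\geq1$,
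\[
r\psi(m)\leq\log\E e^{mM_r}+C\log\Big(2+\frac r{m\ell^2}\Big).
\]
\item For $1\leq A\leq r$ and $0<2m\leq\eps\leq1$,
\[
\log\E e^{mM_r}\leq\frac{\log\E e^{(1+\eps)mX_{r+2A}}}{1+\eps}+Cm\Big(G(A)+\frac{\ell^2}A+\log(2r\ell)\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For Point 1, decompose according to the cells visited at the endpoints of the $J_i$. The function $q_r$ bounds both the transition probability and the transition density between cells. Then use $(\sum x_i)^m\leq\sum x_i^m$, independence, and $\sum_zq_r(z)^m\leq C(1+r/m\ell^2)^{d/2}$. The last assertion follows by taking $r_i=r$ and $k\to\infty$.

For Point 2, condition (\ref{back}) with $A'=A$ on the environment in $[0,r]$. This bounds $\Xi_r$ by the conditional mean of a copy of $X_{r+2A}$, plus $2g(A)+C\ell^2/A+C\log(3r)$. Conclude by Jensen's inequality, Lemma \ref{reg}, and H\"older's inequality with exponents $1+\eps$ and $(1+\eps)/\eps$.
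\end{proof}

\begin{lemma}\label{psi}
\begin{enumerate}
\item For $t\geq3$ we have $\psi(c/G(t))\leq1/(4t)$, $G(3t)\leq CG(t)$ and $\sigma(t)\leq CG(t)$.
\item There are $L\geq8$ and $C_1$, depending only on $d$, with the following property. Let $3\leq A\leq t/2$ satisfy $\max(G(A),\log t)\leq G(t)/L$, and assume that $m:=C_1\log(t/A)/G(t)\leq1$. Then $mG(t)\geq8$, and $\log\E e^{mX_r}\geq mG(t)/4$ for some $r\leq t$. In particular $\psi(m)\geq1/t$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Proof of Point 1.} Use Lemma \ref{coarse} with $r=A=t/3$, $\ell^2=tG(t)$, $\eps=1$ and $m=c/G(t)$. By (\ref{expmom}) it gives $\psi(m)\leq C/t$, and by convexity we may lower $C$ to $1/4$ by lowering $c$. For $r\leq3t$, subadditivity gives $g(r)\leq3G(t)$. For $Y=X_r$ or $F_r$, Lemma \ref{chen} then gives
\begin{equation}\label{varbound}
m^2\Var[Y]/2\leq r\psi(m)+mg(r)\leq C.
\end{equation}

\emph{Proof of Point 2.} Write $G=G(t)$, and pick $r\leq t$ with $g(r)+\sqrt{\Var[X_r]}\geq G/2$. If $L$ is large, Point 1 forces $r>3A$. Let $\varphi$ be as in Lemma \ref{chen} for $Y=X_r$. Apply Lemma \ref{coarse} to the length $r-2A$, with exponent $m/8$, $\ell^2=8A/m$ and $\eps=1$. Since $\psi\geq0$, we get
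\[
\varphi(m/4)\geq-C(G(A)+\log t)-C\log(t/A)/m\geq-G/8
\]
if $L$ and $C_1$ are large. If $g(r)\geq G/4$, convexity gives $\varphi(m)\geq3g(r)+4\varphi(m/4)\geq G/4$. Otherwise $\Var[X_r]\geq G^2/16$, and $\varphi(m)\geq-G/4+mG^2/32\geq G/4$.
\end{proof}

\section{Main results\label{MAIN}}

The results on the scale come first, then those on the tails. Their proofs are collected in the third subsection.

\subsection{Results on the scale of the fluctuations}

\begin{theorem}\label{growth}
There is $n_0=n_0(d)$, and for each integer $n\geq n_0$ a time $t_n=t_n(d)$, with the following property. Define $\kappa$ by $2^{n\kappa}=L$. If $t\geq t_n$, $G(t)\geq t^\kappa$ and $G(2^{-n}t)\leq G(t)/L$, then $G(2^nt)\geq LG(t)$.
\end{theorem}

\begin{corollary}\label{scale}
For $\vartheta>0$ there is $t_*=t_*(d,\vartheta)$ with the following property. Assume that $G(t')\geq(t')^\vartheta$ for one time $t'\geq t_*$; by Lemma \ref{psi}, (H) implies this for some $\vartheta$. Then there is $\kappa\in(0,1/2]$ such that, for all large $\tau$ and all $N\geq1$:
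\begin{enumerate}
\item $cN^\kappa\leq G(N\tau)/G(\tau)\leq C\sqrt N$, and $\sigma(\tau)\asymp G(\tau)$;
\item $\psi(k/G(\tau))\asymp1/\tau$ for each fixed $k>0$;
\item $\PP[Y\geq NG(\tau)]\geq e^{-CN}$ for $Y=X_{N\tau}$ and for $Y=F_{N\tau}$.
\end{enumerate}
\end{corollary}

Let us explain the mechanism. Suppose that a very high peak, of height $Y$, has probability at least $e^{-mY}$ in any one of $K$ windows. By log-concavity, moderate gains in all the windows at once cost no more than $m$ per unit of height. Integrating over these gains multiplies the moment of order $(1-\eps)m$ by $\eps^{-K}$. The price is a factor $(ms)^{-K}$, where $s$ is the typical size of a weight. If $G$ varied slowly, orthogonality between scales would make $s$ much smaller than $G$. We could then lower $m$ again and again, until Lemma \ref{psi} is contradicted.

\subsection{Results on the tails}

In this subsection we assume (H), and set $\delta=\kappa/(4d)$. We let $t$ be large, $2\leq N\leq t^\delta$ and $a=N\sigma(t/N)$.

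\begin{theorem}\label{upper}
We have $tI(a/t)\asymp N$, and the supremum defining $I(a/t)$ is attained at some $m\leq C/G(t/N)$. For $Y=F_t$ and for $Y=X_t$,
\[
N^{-C}e^{-tI(a/t)}\leq\PP[Y\geq a]\leq e^{-tI(a/t)}.
\]
\end{theorem}

\begin{theorem}\label{lower}
If $Q$ has compact support, then $\PP[F_t\leq-a]\leq Ce^{-cN^{d+1}}$. If $Q\geq0$, then $\PP[F_t\leq-a]\geq e^{-CN^{d+1}}$.
\end{theorem}

The number $N$ counts time blocks of length $t/N$. To raise $F_t$ it is enough to improve one chain of $N$ blocks. To lower it, one must spoil each of the roughly $N^{d+1}$ space-time blocks which the polymer can afford to visit.

Both proofs use the following consequence of Corollary \ref{scale}, Point 1. It allows us to move constants from the level $a$ to the parameter $N$: if $N\leq N'$ and $t/N'$ is large, then
\begin{equation}\label{move}
c\,(N'/N)^{1/2}\leq\frac{N'G(t/N')}{NG(t/N)}\leq C(N'/N)^{1-\kappa}.
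\end{equation}

\subsection{Proofs}

\begin{proof}[Proof of Theorem \ref{growth}]
Let $T=2^nt$ and $G=G(T)$, and suppose that $G<LG(t)$. We take $n$ large, and then $t$ large depending on $n$. The constants $c,C$ do not depend on $n$, while $C_n$ may. By Lemma \ref{psi} and (\ref{expmom}), there are $m_0=c/G$ and $m_*\leq Cn/G$ such that
\begin{equation}\label{ends}
\psi(2m_0)\leq\frac1{4T},\qquad\psi(m_*)\geq\frac1t,\qquad\E e^{4m_0|X_r|}\leq C\quad(r\leq T).
\end{equation}
Set $K=n^2$, $N_0=n^{10}$ and $\eps=c_0/\sqrt n$, where $c_0=c_0(d)$ is chosen in Step 4.

Call a random variable $R$ \emph{negligible} if $\E e^{|R|/C_n}\leq T^{C_n}$. A sum of at most $C_n$ negligible variables is negligible. Since $G\geq t^\kappa$, Jensen's inequality shows that a negligible $R$ satisfies, for every event $\mathcal A$,
\begin{equation}\label{negl}
\|R\|_2=o(G),\qquad\E e^{C_n|R|/G}\leq2,\qquad\E\big[|R|\,\big|\,\mathcal A\big]\leq C_n\big(\log T-\log\PP[\mathcal A]\big).
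\end{equation}

\step{Step 1: windows with small weights.} Consider the pinned polymer on $[0,T]$. Let $s\in t\Z\cap[T/4,3T/4]$. By Lemma \ref{junction}, $F-P_s-P'_s$ is negligible. Lemma \ref{coarse}, with one interval, $\ell^2=TG$, $A=T/8$ and exponent $m_0$, gives $\E e^{m_0P_s}\leq C$. By time reversal the same holds for $P'_s$. Since $\|F\|_2\leq CG$, it follows that
\[
\|P_s\|_2+\|P'_s\|_2\leq CG.
\]

For the purpose of the next estimate, extend this sequence $P_s$ by zero to all of $t\Z$. For $k\geq2$ let $T_k=2^kt$, and let $\bar P^k(s)$ be the average of $P$ over $t\Z\cap[s,s+T_k/2)$. The filter $P\mapsto\bar P^k(\cdot+T_k)-\bar P^k$ has a Fourier multiplier bounded by $C\min(2^k|\theta|,2^{-k}|\theta|^{-1})$ on $[-\pi,\pi]$. By Plancherel's identity,
\[
\sum_{k\geq2}\sum_{s\in t\Z}\E\big|\bar P^k(s+T_k)-\bar P^k(s)\big|^2\leq C2^nG^2.
\]
Thus the inner sum is at most $4C2^nG^2/n$ for all but at most $n/4$ values of $k$. We call the remaining $k\in[2,3n/4]$ \emph{good}.

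Fix a good $k$, and note that $(K+1)T_k\leq T/4$. Averaging over $s_0\in t\Z\cap[T/4,T/2)$, we find an $s_0$ with the following property. For $0\leq i\leq K$ let $J_i=t\Z\cap[s_0+iT_k,s_0+iT_k+T_k/2)$, and let $\bar P_i,\bar P'_i$ denote averages over $J_i$. Then
\[
\sum_{i=1}^K\E|\bar P_i-\bar P_{i-1}|^2\leq CKG^2/n.
\]
Put $J_{-1}=\{0\}$ and $J_{K+1}=\{T\}$. For $0\leq i\leq K+1$, let $w_i$ be the average of $w(s,s')$ over $J_{i-1}\times J_i$. Up to negligible errors,
\begin{equation}\label{wP}
w_0=\bar P_0,\qquad w_i=\bar P_i-\bar P_{i-1}\quad(1\leq i\leq K),\qquad w_{K+1}=\bar P'_K.
\end{equation}

In Steps 2 to 5 we prove the following claim.
\begin{equation}\label{claim}
\text{If }m_1\in[2m_0,m_*]\text{ and }\psi(m_1)\geq\frac{N_0}{T_k},\text{ then }\psi((1-\eps)m_1)\geq\frac1{4T_k}.
\end{equation}
Let $m=(1-4\eps)m_1$ and $m_2=(1+\eps)m_1$. By Lemma \ref{logc}, the function
\[
U(y)=-\log\E\big[e^{m_0(w_0+w_{K+1})};\ w_i\geq y_i\text{ for }1\leq i\leq K\big]
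\]
is convex. It is also non-decreasing in each variable. We will estimate in two ways the quantity
\begin{equation}\label{Psi}
\Psi:=\E\exp\Big(m_0(w_0+w_{K+1})+m\sum_{i=1}^Kw_i\Big)=m^K\int_{\R^K}e^{m\sum y_i-U(y)}\,dy.
\end{equation}

\step{Step 2: a typical point.} By Step 1, with probability at least $1/2$,
\[
\sum_{i=1}^K|w_i|\leq CKG/\sqrt n,\qquad\sum_{i=1}^Kw_i\geq-CG,\qquad w_0+w_{K+1}\geq-CG.
\]
Tile $\R^K$ by cubes of side $1/m$. The $\ell^1$ ball of radius $CKG/\sqrt n$ meets at most $(C(1+mG/\sqrt n))^K\leq(C\sqrt n)^K$ of them. One cube thus carries a proportion at least $(C\sqrt n)^{-K}$ of the above event. Its lower corner $y^0$ satisfies
\begin{equation}\label{typical}
U(y^0)\leq K\log(C\sqrt n),\qquad m\sum_iy_i^0\geq-CK,\qquad|y^0|_\infty\leq CKG.
\end{equation}

\step{Step 3: $K$ distant points.} From now on $\ell^2=tG$. By (\ref{ends}) and Lemma \ref{coarse}, Point 2, with $A=t$,
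\begin{equation}\label{Mbound}
\E e^{2m_0M_r}\leq C\qquad(t\leq r\leq3T/4).
\end{equation}
Each factor $C(1+r/m_0\ell^2)^{d/2}$ in Point 1 of that lemma is at most $e^{Cn}$. In particular $M:=M_{T_k/4}$ satisfies $\log\E e^{m_1M}\geq N_0/4-Cn$.

Let $Y$ maximize $e^{m_2y}\PP[M\geq y]$ over $y\geq0$, and let $\Lambda$ be the maximum. Integrating the tail gives $\E e^{m_1M}\leq1+\Lambda/\eps$, so $\Lambda\geq e^{N_0/5}$. Consequently
\begin{equation}\label{peak}
Y\geq\frac{N_0}{5m_2},\qquad\PP[M\geq Y]\geq e^{-m_2Y},\qquad\PP[M\geq Y+y]\leq e^{-m_2y}\,\PP[M\geq Y]
\end{equation}
for all $y\geq0$.

Fix $1\leq i\leq K$, and let $D=[s_0+iT_k-T_k/2,\,s_0+iT_k-T_k/4]$. This interval lies between $J_{i-1}$ and $J_i$, at distance at least $t$ from both. Condition on the event $\mathcal A=\{M_D(0,0)\geq Y\}$; this does not affect the environment outside $D$. By stationarity, (\ref{peak}) and $m_0\leq m_2/2$,
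\[
\E\big[e^{m_0M_D(z,z')}\,\big|\,\mathcal A\big]\leq2e^{m_0Y}\qquad\text{for all }z,z'.
\]
We can therefore repeat the proof of Lemma \ref{coarse}, Point 1, under the conditional law, with at most three intervals and with (\ref{Mbound}). For $s\in J_0\cup\dots\cup J_{i-1}$ it gives
\[
\E[e^{m_0P_s}\,|\,\mathcal A]\leq e^{Cn},\qquad\E[e^{m_0(P'_s-Y)}\,|\,\mathcal A]\leq e^{Cn}.
\]
For $s\in J_i\cup\dots\cup J_K$ the same bounds hold with $P$ and $P'$ exchanged. Moreover (\ref{back}), Lemma \ref{reg} and (\ref{negl}) give
\[
\E[(Y-F)_+\,|\,\mathcal A]\leq CG+C_n(\log T+m_2Y).
\]
Recall that $w(s,s')\geq F-P_s-P'_{s'}$. By Markov's inequality, with conditional probability at least $1/2$ we have $w_j\geq Y\mathbf 1_{j=i}-B$ for all $0\leq j\leq K+1$, where
\[
B=CK\big(nG+C_n(\log T+m_2Y)\big).
\]
With $\mathbf 1=(1,\dots,1)$, the point $y^i=Ye_i-B\mathbf 1$ thus satisfies
\begin{equation}\label{far}
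U(y^i)\leq m_2Y+2m_0B+1.
\end{equation}
Since $Y\geq cN_0G/n$, and since $m_2\to0$ as $t\to\infty$, we have $B+|y^0|_\infty\leq n^{-5}Y$.

\step{Step 4: lower bound on $\Psi$.} For $z\in[0,1/(\eps m)]^K$ let $\Theta=\sum z_i/Y$. Then $\Theta\leq K/(\eps mY)\leq1$ and $\Theta(B+|y^0|_\infty)\leq1/m$. Hence, coordinatewise,
\[
(1-\Theta)y^0+\sum_i\frac{z_i}Yy^i\geq y^0+z-\mathbf 1/m.
\]
Convexity and monotonicity of $U$, with (\ref{typical}) and (\ref{far}), give
\[
U(y^0+z-\mathbf 1/m)\leq K\log(C\sqrt n)+m_2\sum z_i+3.
\]
Integrate over $z$ in (\ref{Psi}), using $m_2-m\leq10\eps m$. We obtain $\Psi\geq(C\eps\sqrt n)^{-K}$, where $C$ does not depend on $c_0$. We fix $c_0$ so that $\Psi\geq e^K$.

\step{Step 5: upper bound on $\Psi$.} By (\ref{wP}) and Lemma \ref{junction}, the exponent in (\ref{Psi}) is at most the average over $(s,s')\in J_0\times J_K$ of
\[
V=m_0P_s+m_0P'_{s'}+mX(s,\gamma_s;s',\gamma_{s'}),
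\]
plus $m$ times a negligible variable. Jensen's and H\"older's inequalities and (\ref{negl}) give $\Psi\leq2\max_{s,s'}(\E e^{(1+\eps)V})^{1/(1+\eps)}$.

If $\gamma_s\in\square_z$, then $e^{P_s}\leq q_s(z)e^{M_{[0,s]}(0,z)}$, and similarly for $P'_{s'}$. Sum over the cells of $\gamma_s$ and $\gamma_{s'}$, and use independence, (\ref{Mbound}) and Lemma \ref{coarse}, Point 2, with $A=t$:
\[
\E e^{(1+\eps)V}\leq e^{Cn}\,\E e^{(1+\eps)mM_{s'-s}}\leq\exp\big(Cn+2KT_k\,\psi((1+\eps)^2m)\big).
\]
Since $(1+\eps)^2m\leq(1-\eps)m_1$, Step 4 yields $K\leq Cn+2KT_k\psi((1-\eps)m_1)$. As $K=n^2$, this proves (\ref{claim}).

\step{Step 6: iteration.} Choose good $k_1<\dots<k_J$ with $2^{k_1}\geq N_0$, $2^{k_{j+1}-k_j}\geq4N_0$ and $J\geq cn/\log n$. Starting from $\psi(m_*)\geq1/t$, repeated use of (\ref{claim}) gives
\[
\psi\big((1-\eps)^jm_*\big)\geq\frac1{4T_{k_j}}>\psi(2m_0).
\]
The second inequality ensures $(1-\eps)^jm_*>2m_0$, so that the induction continues up to $j=J$. Thus $(1-\eps)^J\geq c/n$. But $(1-\eps)^J\leq\exp(-c\sqrt n/\log n)$, a contradiction for large $n$.
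\end{proof}

\begin{proof}[Proof of Corollary \ref{scale}]
Choose $n\geq n_0$ with $2\kappa\leq\min(\vartheta,1)$. Let $j$ maximize $G(2^{jn})L^{-j}$ over $0\leq j\leq\lceil n^{-1}\log_2t'\rceil$. The maximum is at least $(t')^\kappa/L$, and $G(t)\leq Ct$. So if $t_*$ is large, then $j\geq1$ and $t=2^{jn}\geq t_n$, and this $t$ satisfies the hypotheses of Theorem \ref{growth}. The theorem's conclusion implies its hypotheses at $2^nt$. By induction and monotonicity, $G(N\tau)\geq cN^\kappa G(\tau)$ for all large $\tau$.

Lemma \ref{psi}, Point 2, now applies at every large time $\tau$, with $A$ a fixed small multiple of $\tau$. Let $m=C/G(\tau)$ and $r\leq\tau$ be as given there. Then $\psi(m)\geq1/\tau$, while $\psi(c/G(\tau))\leq1/\tau$. Multiplying $\tau$ by suitable constants gives Point 2.

Let $N\geq16$ and $Y=X_{N\tau}$ or $F_{N\tau}$. Cut $[0,N\tau]$ into at least $N-1$ intervals of length $r$, and a remainder shorter than $r$. Superadditivity gives
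\[
\log\E e^{mY}\geq mG(\tau)\Big(\frac{N-1}4-1\Big)\geq N,
\]
while $\E e^{2mY}\leq e^{CN}$ by Point 2. The Paley--Zygmund inequality yields
\begin{equation}\label{PZ}
\PP[Y\geq cNG(\tau)]\geq e^{-CN}.
\end{equation}
Taking $N=16$ and recalling that $\E F_t\leq0$, we get $\sigma\geq cG$, hence $\sigma\asymp G$. The first inequality of (\ref{varbound}), with $r=N\tau$ and $m=c/G(\tau)$, gives $\sigma(N\tau)\leq C\sqrt NG(\tau)$. This proves Point 1. Point 3 follows from (\ref{PZ}) and (\ref{move}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Let $\tau=t/N$ and $G=G(\tau)$. By the choice of $\delta$, $N^d/G\to0$ uniformly as $t\to\infty$. The upper bound on the probability is Chernoff's inequality.

\step{Step 1: the rate function.} By Lemma \ref{chen}, $\psi(m)/m$ is convex. By Corollary \ref{scale} it tends to $0$ with $m$. Hence $\psi(m)/m^2$ is non-decreasing. Therefore $\tau\psi(m)\leq C(mG)^2$ for $m\leq1/G$, and $\tau\psi(m)\geq c(mG)^2$ for $1/G\leq m\leq1$. Since $a/t\asymp G/\tau$, the first two assertions follow.

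\step{Step 2: moments at finite time.} Let $0<m\leq C/G$. Apply Lemma \ref{coarse} with $A=\tau/2$, $r=t-\tau$, $\ell^2=A/m$, $\eps=2m$, and exponent $m/(1+\eps)$:
\[
(t-\tau)\,\psi\Big(\frac m{1+\eps}\Big)\leq\frac{\log\E e^{mX_t}}{1+\eps}+C\log N.
\]
By convexity and Corollary \ref{scale}, $\psi(m)\leq C/\tau$ and $\psi(m)-\psi(m/(1+\eps))\leq C\eps/\tau$. Also $|\log\E e^{mX_t}|\leq CN$ and $\eps N\leq C$. Thus
\begin{equation}\label{finite}
\log\E e^{mY}\geq t\psi(m)-C\log N.
\end{equation}

\step{Step 3: from moments to probabilities.} By Lemma \ref{logc}, $U(y)=-\log\PP[Y+\mathcal E\geq y]$ is convex. Let $a'=a+G$, and let $m$ be the right derivative of $U$ at $a'$. Corollary \ref{scale}, Point 3, and (\ref{move}) give $U(0)\leq C$ and $U(2a')\leq CN$. Hence $m\leq C_2/G$ for a constant $C_2$. The function $my-U(y)$ is maximal at $a'$, so its maximum is at least $-C$. If $m=0$, then $U(a')\leq C$, and (\ref{Ua}) below holds. Otherwise write
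\[
\E e^{mY}\leq m\int_\R e^{my-U(y)}\,dy.
\]
The part $y\leq0$ contributes at most $1$. So does the part $y\geq Ca'$ for a large $C$, by Chernoff's inequality with exponent $2C_2/G$. Therefore $\E e^{mY}\leq CNe^{ma'-U(a')}$. Together with (\ref{finite}), this gives
\begin{equation}\label{Ua}
U(a')\leq ma-t\psi(m)+C\log N\leq tI(a/t)+C\log N.
\end{equation}
Finally $\PP[Y\geq a]\geq e^{-U(a')}-e^{-G}$. The last term is at most half of the first one, because $U(a')\leq CN$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Again let $\tau=t/N$ and $G=G(\tau)$. By (\ref{move}), it suffices to prove the upper bound at some level $-CNG$, and the lower bound at some level $-cNG$ for large integers $N$. The estimates below hold whenever $\tau$ is large and $N^d\leq G^2$.

\step{Step 1: a fan of paths.} Let $t_j=t(1-1/N)^j$ and $\tau_j=t_j/N=t_j-t_{j+1}$. Let $\tau_*$ be a time beyond which Corollary \ref{scale} applies, and let $J$ be the first index with $\tau_J\leq\tau_*$. Set $G_j=CG(1-1/N)^{j\kappa}$, so that $G(\tau_j)\leq G_j$ for $j<J$. Then $\sum G_j\leq CNG$ and $\sum G_j^2\leq CNG^2$.

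Let $\xi_j=\sqrt{\tau_jG_j}$. Let $f$ be piecewise linear, with $f(0)=0$ and $f(t_j)=N\xi_j$ for $0\leq j\leq J$. Since $f(t_j)-f(t_{j+1})\leq\xi_j$, we have $\int_0^tf'^2\leq CNG$. Let $\zeta$ be uniform on $[0,1]^d$, and let $x_j=b_{t_j}+f(t_j)\zeta$. The relative entropy of the law of $(x_j)$ with respect to that of $(b_{t_j})$ is at most $CNG$. Jensen's inequality thus gives $F_t\geq Y-CNG$, where
\[
Y=E_{b,\zeta}\Big[X(0,0;t_J,x_J)+\sum_{j<J}X^\circ(t_{j+1},x_{j+1};t_j,x_j)\Big].
\]
Here $X^\circ\leq X$ is the variable of Lemma \ref{tube}, sheared so that its tube follows the segment between its endpoints.

\step{Step 2: upper bound.} The terms of $Y$ are independent. Since $t_J\leq CN$, the first one has mean at least $-CN$ and variance at most $CN$. The $j$th term of the sum has mean at least $-CG_j$.

Fix $b$. The tubes attached to two values $\zeta,\zeta'$ are at distance at least $N\xi_{j+1}|\zeta-\zeta'|-2R_0\xi_j$ from each other. As $Q$ has compact support, the two corresponding variables $X^\circ$ are independent unless $|\zeta-\zeta'|\leq C/N$. The average over $\zeta$ therefore has variance at most $CN^{-d}G_j^2$, and averaging over $b$ preserves this bound. Altogether,
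\[
\E Y\geq-CNG,\qquad\Var[Y]\leq C(N^{1-d}G^2+N)\leq CN^{1-d}G^2.
\]
Since $Y$ is a convex function of $W$, Lemma \ref{chen} gives $\PP[Y\leq\E Y-NG]\leq e^{-cN^{d+1}}$.

\step{Step 3: spoiling one block.} Let $A=\eta\tau$ and $\ell^2=\eta^2\tau G$, for a small constant $\eta$. Taking expectations in (\ref{back}), and using Lemma \ref{reg} and Corollary \ref{scale}, we get
\[
\E M_\tau\leq C\big(G(A)+\ell^2/A+\log\tau\big)\leq C\eta^\kappa G
\]
for large $\tau$. On the other hand $M_\tau\geq X_\tau$. Hence $\E(M_\tau)_+\geq cG$ by Corollary \ref{scale}, Point 3, and $\E(M_\tau)_-^2\leq CG^2$, with constants independent of $\eta$. For small $\eta$ it follows that $\E(M_\tau)_-\geq cG/2$. By the Paley--Zygmund inequality, and by Lemma \ref{coarse}, Point 2, there is $\alpha>0$ such that
\begin{equation}\label{block}
\PP[M_\tau\leq-\alpha G]\geq c,\qquad\PP[M_\tau\geq y]\leq Ce^{-cy/G}.
\end{equation}

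\step{Step 4: lower bound.} Let $M_i=M_{[(i-1)\tau,i\tau]}$, and define the allowance
\[
\pi(z,z')=\alpha'G\big(|z-z'|^2+|z|^2/N^2\big),\qquad\alpha'=\min\big(\eta^2/16,\,\alpha/32d\big).
\]
Consider the independent events
\begin{align*}
\mathcal A&=\{M_i(z,z')\leq-\alpha G+\pi(z,z')\text{ for all }2\leq i\leq N\text{ and all }z,z'\},\\
\mathcal B&=\{M_1(0,z')\leq\alpha NG/4+\pi(0,z')\text{ for all }z'\}.
\end{align*}
By (\ref{block}), $\PP[\mathcal B]\geq1-Ce^{-cN}$. The $M_i(z,z')$ are increasing functions of the Hamiltonians of the paths, and these have non-negative covariances because $Q\geq0$. Pitt's theorem \cite{Pi} states that such Gaussian families are positively associated. Therefore, by (\ref{block}),
\[
-\log\PP[\mathcal A]\leq CN\sum_{z,z'}e^{-c\pi(z,z')/G}\leq CN^{d+1}.
\]

Let $z_i$ be the cell of $b_{i\tau}$, and let $\Delta_i=b_{i\tau}-b_{(i-1)\tau}$. Since $\sum|b_{i\tau}|^2\leq N^2\sum|\Delta_i|^2$,
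\[
\sum_{i=1}^N\pi(z_{i-1},z_i)\leq\frac{\alpha NG}8+\sum_{i=1}^N\frac{|\Delta_i|^2}{4\tau}.
\]
The exponential of the last sum has $E_b$-expectation $2^{dN/2}$. Hence $F_t\leq-\alpha NG/2$ on $\mathcal A\cap\mathcal B$, as soon as $N$ and $\tau$ are large.
\end{proof}

\section{Tail exponents and the law of the iterated logarithm\label{APPL}}

\subsection{The hypothesis and the tail exponents}

\begin{proposition}\label{hyp}
Hypothesis (H) holds in each of the following cases.
\begin{enumerate}
\item The dimension is arbitrary, and the covariance is $\beta^2Q$ with $\beta\geq\beta_0(d,Q)$.
\item $d=1$ and $Q\geq0$.
\item $Q(x)\geq c(1+|x|)^{-\theta}$ for some $0\leq\theta<2$.
\end{enumerate}
\end{proposition}

\begin{proof}
The conclusion of Corollary \ref{scale} implies (H), so we only check its hypothesis.

In Point 1, rescale the covariance to $Q_\beta(x)=Q(\rho x)/Q(0)$, where $\rho^{-2}=\beta^2Q(0)$. For large $\beta$ this satisfies (\ref{norm}), and $Q_\beta\to1$ locally uniformly. Fix $t'\geq\max(2,t_*(d,1/3))$, which does not depend on $\beta$. As $\beta\to\infty$, the difference between $X_{t'}$ and the Hamiltonian of the constant path tends to $0$ in $L^2$. Thus $\Var[X_{t'}]\to t'$, and $G(t')\geq(t')^{1/3}$ for large $\beta$.

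For Points 2 and 3, let $\nu_s$ be the law of $\gamma_s$ under $\PP$ for the pinned polymer. Projecting on the first Wiener chaos gives
\[
G(t)^2\geq\Var[X_t]\geq\int_0^t\iint Q(x-y)\,\nu_s(dx)\,\nu_s(dy)\,ds.
\]
By Lemma \ref{tube}, $\nu_s$ gives mass at least $1/4$ to the ball of radius $R_0\sqrt{tG(t)}$. The right-hand side is therefore at least $ct(tG(t))^{-\theta/2}$, with $\theta=1$ in Point 2 by the Cauchy--Schwarz inequality. Hence $G(t)\geq ct^{(2-\theta)/(4+\theta)}$.
\end{proof}

\begin{corollary}\label{expo}
Assume (H), and let $Q$ be non-negative with compact support.
\begin{enumerate}
\item The family $(F_t-\E F_t)/\sigma(t)$ is tight as $t\to\infty$. Each of its limit laws has variance $1$, has support unbounded in both directions, and is not Gaussian.
\item If $\sigma(t)\asymp t^\chi$, then uniformly in $C\leq x\leq t^c$,
\[
-\log\PP[F_t\geq x\sigma(t)]\asymp x^{\frac1{1-\chi}},\qquad-\log\PP[F_t\leq-x\sigma(t)]\asymp x^{\frac{d+1}{1-\chi}}.
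\]
The same estimates hold for the tails of every limit law.
\end{enumerate}
\end{corollary}

\begin{proof}
The function $N\mapsto N\sigma(t/N)$ is continuous, so every level between its values at $2$ and $t^\delta$ is of the form treated in Section \ref{MAIN}. By (\ref{move}), $x=N\sigma(t/N)/\sigma(t)$ lies between $c\sqrt N$ and $CN^{1-\kappa}$. Theorems \ref{upper} and \ref{lower}, with $|\E F_t|\leq C\sigma(t)$, then give uniformly integrable squares and unbounded support. They also give a lower tail at most $C\exp(-cx^{(d+1)/(1-\kappa)})$, which is lighter than Gaussian. In Point 2 we have $x\asymp N^{1-\chi}$.
\end{proof}

The upper tail estimate in Point 2 uses no assumption on the sign or range of $Q$. In the setting of \cite{V}, where $\chi=1/2$, it gives back the Gaussian exponent $2$.

\subsection{Almost sure deviations}

By Theorem \ref{upper}, the convex function $I$ is positive on $(0,\infty)$, hence invertible. For $\theta>0$ let $a_\theta(t)=tI^{-1}(\theta t^{-1}\log\log t)$.

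\begin{theorem}\label{lil}
Assume (H).
\begin{enumerate}
\item Almost surely, $\limsup_{t\to\infty}F_t/a_1(t)=1$. Moreover $a_1(t)\asymp N\sigma(t/N)$ with $N=\log\log t$.
\item Let $Q$ be non-negative with compact support, and let $a_-(t)=N\sigma(t/N)$ with $N=(\log\log t)^{1/(d+1)}$. Almost surely, $-C\leq\liminf_{t\to\infty}F_t/a_-(t)\leq-c$.
\end{enumerate}
\end{theorem}

If $\sigma(t)\asymp t^\chi$, the two envelopes have orders $t^\chi(\log\log t)^{1-\chi}$ and $t^\chi(\log\log t)^{(1-\chi)/(d+1)}$. For $d=1$ and $\chi=1/3$, the powers of $\log\log t$ are the values $2/3$ and $1/3$ found for solvable models.

Several questions remain open here. We do not show that $\chi$ exists, nor that the limit law is unique. We verify (H) only in the cases of Proposition \ref{hyp}, although we expect it throughout the strong disorder phase. Finally, we do not identify the constant in the lower tail.\medskip

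\begin{proof}[Proof of Theorem \ref{lil}]
By It\^o's formula, $F$ is a continuous semimartingale whose drift and bracket grow at bounded rates. Hence $F_t-F_{\lfloor t\rfloor}=O(\log t)$ almost surely, and we may consider integer times in the envelope bounds.

\step{Proof of Point 1.} By Theorem \ref{upper}, $a_\theta(t)=N\sigma(t/N)$ for some $N\asymp\log\log t$. With (\ref{move}), this gives the second assertion. By concavity of $I^{-1}$, we have $a_\theta\leq\theta a_1$ for $\theta>1$, and $a_\theta\geq\theta a_1$ for $\theta<1$. Also $a_1(t)/t$ is eventually decreasing.

Let $\theta>1$, and let $m$ attain the supremum in $I(a_\theta(T)/T)$. By Jensen's inequality, the conditional expectation of $e^{mF_T}$ given the environment up to time $t$ is at least $e^{mF_t-mG(T)}$. Moreover $mG(T)\leq C\sqrt{\log\log T}$. Stopping at the first passage above $a_\theta(T)$ gives
\[
\PP\Big[\max_{t\leq T}F_t\geq a_\theta(T)\Big]\leq e^{mG(T)}e^{T\psi(m)-ma_\theta(T)}=(\log T)^{-\theta+o(1)}.
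\]
The Borel--Cantelli lemma along $T=\lceil\theta^k\rceil$ shows that the upper limit is at most $\theta^2$.

Now let $\theta<1$, and $t_k=\exp(k^{1+\eta})$ with $\eta>0$ and $(1+\eta)\theta<1$. The variables $Y_k=X(t_{k-1},0;t_k,0)$ are independent. By Theorem \ref{upper}, the probabilities $\PP[Y_k\geq a_\theta(t_k-t_{k-1})]$ have an infinite sum, so infinitely many of these events occur. Argue as for (\ref{back}), with $\ell=1$ and without the last piece, and use Lemma \ref{reg}. This gives
\[
\E(Y_k-F_{t_k})_+\leq C\big(G(t_{k-1})+\log t_k\big).
\]
After division by $G(t_k)$ this is summable, by Corollary \ref{scale}. Hence $F_{t_k}\geq Y_k-o(G(t_k))$ almost surely, and the upper limit is at least $\theta$. Let $\theta\to1$ in both bounds.

\step{Proof of Point 2.} Let $T=2^k$, and let $\Delta$ be a power of $2$ comparable to $T/\log T$. By Theorem \ref{lower} and (\ref{move}), for a large constant $C$, each multiple $t$ of $\Delta$ in $[T,2T]$ satisfies $\PP[F_t\leq-Ca_-(T)]\leq(\log T)^{-3}$.

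By Jensen's inequality and (\ref{expmom}), $\E\exp(-c(F_{t+r}-F_t)/G(r))\leq C$. A union bound shows that, outside an event of probability $C(\log T)^{-3}$, the increment of $F$ over every dyadic subinterval of $[T,2T]$ of length $r\in[1,\Delta]$ is at least $-CG(r)\log(T/r)$. By Corollary \ref{scale}, these bounds add up to $o(G(T))$ over dyadic $r$. Thus $F_t\geq-Ca_-(T)$ at all integers of $[T,2T]$, except with probability $O(k^{-2})$. This proves the first inequality.

For the second, let $t_k=\exp(k^2)$ and $N_k=\lceil c(\log k)^{1/(d+1)}\rceil$. Let $\mathcal A_k,\mathcal B_k$ be the events of Step 4 in the proof of Theorem \ref{lower}. For small $c$ and large $k$ we have $\PP[\mathcal A_k]\geq1/k$. These events are independent, because $t_k/N_k\geq t_{k-1}$, so infinitely many occur. The event $\mathcal B_k$ is independent of $(\mathcal A_j)_{j\geq k}$. Decomposing according to the last $k\in[k_0,k_1]$ for which $\mathcal A_k$ occurs, we get
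\[
\PP\Big[\bigcup_{k=k_0}^{k_1}(\mathcal A_k\cap\mathcal B_k)\Big]\geq\inf_{k\geq k_0}\PP[\mathcal B_k]\cdot\PP\Big[\bigcup_{k=k_0}^{k_1}\mathcal A_k\Big].
\]
Since $\PP[\mathcal B_k]\to1$, almost surely $\mathcal A_k\cap\mathcal B_k$ occurs infinitely often. On this event $F_{t_k}\leq-ca_-(t_k)$.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{logc}]
We first discretize time. Take a partition $(s_k)$ of $[0,T]$ containing all the times involved. Replace the Hamiltonian by $\sum_k\omega_k(b_{s_k})$, where $\omega_k=W(s_k,\cdot)-W(s_{k-1},\cdot)$. Paths are now finite vectors, with Gaussian weight proportional to $e^{-\mathcal K(x)}$, where
\[
\mathcal K(x)=\sum_k\frac{|x_k-x_{k-1}|^2}{2(s_k-s_{k-1})}.
\]
We ignore additive constants, which only translate the weights.

Let $\eta_k=\omega_k(\gamma_k+\cdot)$ be the environment seen from the path. For fixed $\gamma$, the map $\omega\mapsto\eta$ preserves the Gaussian law $\mathcal N$ of the environment. Substitute $x=\gamma+x'$ in the integral defining $F$. Since $\mathcal K$ is quadratic,
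\[
F=\Phi(\eta,\gamma)-\mathcal K(\gamma),\qquad\Phi(\eta,\gamma)=\log\int\exp\Big(\sum_k\eta_k(x'_k)-\mathcal K(x')-\nabla\mathcal K(\gamma)\cdot x'\Big)dx'.
\]
The exponent is affine in $(\eta,\gamma)$, so $\Phi$ is jointly convex. In the same way $P_s=\Phi_s-\mathcal K_{[0,s]}(\gamma)$ and $P'_s=\Phi'_s-\mathcal K_{[s,T]}(\gamma)$, with $\Phi_s,\Phi'_s$ jointly convex, where $\mathcal K_J$ is the part of $\mathcal K$ coming from $J$.

Let $h=\Phi+\mathcal E$. The law of $(\eta,\gamma,h)$ is proportional to
\[
\exp\Big(\sum_k\eta_k(0)-h\Big)\mathbf 1_{\{h\geq\Phi(\eta,\gamma)\}}\,\mathcal N(d\eta)\,d\gamma\,dh,
\]
which is log-concave. In these variables each weight is concave, since
\[
w(s,s')=h-\Phi_s-\Phi'_{s'}-\mathcal K_{[s,s']}(\gamma).
\]
So for every $k$, the function $e^{\min(v_0,k)}\prod_i\mathbf 1_{\{v_i\geq y_i\}}$ is jointly log-concave in $(\eta,\gamma,h,y)$. Pr\'ekopa's theorem \cite{Pr} says that integrating some variables out of a log-concave function leaves a log-concave function. It remains true for integration against a Gaussian measure in infinite dimension \cite{Bo}. This proves the lemma for the discrete model, with $\min(v_0,k)$ in place of $v_0$.

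As the mesh tends to $0$, the Hamiltonian of each continuous path converges in $L^2$. All positive and negative moments of the partition functions stay bounded. Hence $(v_0,\dots,v_K)$ converges in law. The log-concavity inequality passes to the limit by the portmanteau theorem, applied with $y-\eps\mathbf 1$ in place of $y$, followed by $\eps\to0$. Finally let $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{junction}]
By H\"older's and Jensen's inequalities, $\E\langle e^{|\gamma_s|}\rangle\leq e^{CT}$, so $\E|\gamma_s|\leq CT$. Let $\varpi$ be the probability density proportional to $(1+|x|)^{-d-1}$. If $\rho$ is any conditional density of $\gamma_s$, then $\E[\varpi(\gamma_s)/\rho(\gamma_s)]\leq1$. H\"older's inequality therefore gives $\E\rho(\gamma_s)^{-1/(d+2)}\leq T^C$.

Apply this to the density of $\gamma_s$ given $W$ and $\gamma_{s'}$. Its logarithm at $\gamma_s$ is $P_s+\log Z(s,\gamma_s;s',\gamma_{s'})-P_{s'}$, and $\log Z\leq X$ here. This proves the second bound. Apply it next to the density $\rho$ of $\gamma_s$ given $W$, for which $\log\rho(\gamma_s)=P_s+P'_s-F$. This proves one half of the first bound.

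For the other half we show that $\E\rho(\gamma_s)=\E\int\rho^2\leq C$. Let $\bar\rho$ be the density of $\gamma_s$ when the environment in $[s-1,s+1]$ is removed. It is a mixture of densities of Brownian bridge midpoints, so $\bar\rho\leq1$. We have $\rho=\bar\rho\phi/\int\bar\rho\phi$. Here $\phi(x)$ is the average of the exponential of the removed Hamiltonian, under a path measure which is independent of that Hamiltonian. By Jensen's inequality, $\phi(x)$ and $1/\int\bar\rho\phi$ have bounded fourth moments, conditionally on the remaining environment. The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{tube}]
Write $G=G(t)$. Let $f$ vanish at $0$ and $t$, with $\int|f'|^2=1$. By the Cameron--Martin formula and shear invariance,
\[
\Big\langle\exp\Big(\theta\int f'\cdot d\gamma\Big)\Big\rangle=\exp\big(\theta^2/2+\tilde X-X_t\big),
\]
where $\tilde X$ has the law of $X_t$. If the polymer measure of $\{\int f'\cdot d\gamma\geq\theta\}$ exceeds $p$, it follows that $\tilde X-X_t\geq\theta^2/2+\log p$.

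Apply this to the $2d\,2^j$ signed Schauder functions of level $j\geq0$, with $\theta^2=R^2(j+1)G$ and $p=4^{-j}/(8d)$. By (\ref{expmom}), each exceptional event has probability at most $Ce^{-cR^2(j+1)}$ when $R$ is large. So with probability at least $3/4$, the polymer measure gives mass at least $1/2$ to the paths all of whose coefficients obey these bounds. Such paths satisfy
\[
\sup|\gamma|\leq C\sum_j2^{-j/2}R\sqrt{t(j+1)G}=:R_0\sqrt{tG}.
\]

This proves the first assertion. It also shows that $\PP[X_t^\circ\geq-CG]\geq1/2$. Let $v$ be the standard deviation of $X_t^\circ$; Chebyshev's inequality gives $-CG-2v\leq\E X_t^\circ\leq0$. Since $X_t^\circ\leq X_t$, Lemma \ref{chen} and (\ref{expmom}), with $m=c/G$, give $m^2v^2/2\leq C+m(CG+2v)$. Thus $v\leq CG$, and the second assertion follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{reg}]
Cut $\square_0\times\square_0$ into equal cubes of side $h\in[r^{-2}/2,r^{-2}]$. Fix one of them, and let $\langle\cdot\rangle$ be the polymer measure between the endpoints given by its corner. Let $D(b)$ be the supremum of $|H(b+l)-H(b)|$ over affine $l$ with $l(0),l(r)\in[0,h]^d$. By Jensen's inequality, $X$ differs on this cube from its value at the corner by at most $\log\langle e^D\rangle$. Hence the first assertion holds with
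\[
e^R=h^{-2d}\sum_{\text{cubes}}\langle e^D\rangle^2.
\]

For fixed $b$, the Gaussian field $l\mapsto H(b+l)$ has $2d$ parameters. By (\ref{norm}), its increments have variance at most $2r\sup|l-l'|^2$. Dudley's bound and Gaussian concentration give $\E e^{4rD(b)}\leq\exp(Cr^{3/2}h+Cr^3h^2)\leq C$. By H\"older's inequality, $\E\langle e^{2rD}\rangle\leq e^{Cr}$. Therefore $\E\langle e^D\rangle^2\leq(\E\langle e^{2rD}\rangle)^{1/r}\leq C$. There are at most $(2r^2\ell)^{2d}$ cubes, which proves the lemma.
\end{proof}

\end{document}
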